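# Linear response away from equilibrium for almost every Lorentz gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a finite-horizon periodic Lorentz gas in a small electric field with a Gaussian thermostat. We prove that for almost every shape of the scatterers, in the sense of prevalence, the steady current is a $C^{1+\alpha}$ function of the field on a whole neighbourhood of zero. Thus linear response holds at every small nonzero field. For every shape, the current is log-Lipschitz. Both results hold for general families of small forces and for all $C^2$ observables of the map and of the flow.

## 1. Introduction

### Previous results

Let $J(\mathbf E)$ be the steady current of the thermostatted Lorentz gas in the field $\mathbf E$. Chernov, Eyink, Lebowitz and Sinai [CELS] proved that $J$ is differentiable at $\mathbf E=0$. Chernov [C1, C2] constructed Sinai–Ruelle–Bowen (SRB) measures for general small forces, and Chernov and Korepanov [CK] proved a linear response formula for them at zero force. Canestrari [Ca] proved linear response for a small hole, at hole size zero. All these results differentiate at a system with a smooth invariant measure.

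At nonzero field the SRB measure is singular, and Ruelle's theory for smooth hyperbolic systems [R] does not apply because of grazing collisions. The best regularity result I know of is Hölder continuity, due to Demers and Zhang [DZ]. Bonetto, Daems and Lebowitz [BDL] argued, numerically and heuristically, that $J$ is not $C^1$. For piecewise expanding interval maps, linear response typically does fail [B].

Two related results are the following. Chernov and Dolgopyat [CD, Ch. 5] proved a log-Lipschitz bound for the equilibrium diffusion matrix as a function of the position of a scatterer. For Lozi maps, Wormell [W] reduced the convergence of the formal response series to a conjectural "conditional mixing" property on the singularity set.

The 2026 survey of Demers and Liverani asks [DL, Problem 8.9]:

> Can one establish a linear response for a non-zero electric field, or characterize the regularity of $J(E)$ if not differentiable?

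We show that the answer is yes for almost every table.

### Setting

Fix integers $r\ge5$ and $d\ge1$. Let $\mathcal D_0$ be the complement in $\mathbb T^2$ of finitely many convex scatterers with disjoint closures, $C^r$ boundaries and positive curvature. Assume finite horizon: every segment of some length $L$ meets the interior of a scatterer.

Let $\gamma_0:\Sigma\to\partial\mathcal D_0$ be the arclength parametrization, where $\Sigma$ is a union of circles. Fix a smooth field $N:\Sigma\to\mathbb R^2$ transverse to the boundary. For small $u\in C^r(\Sigma)$, let $\mathcal D_u$ be the table with boundary $\gamma_u=\gamma_0+uN$. Every table sufficiently $C^r$-close to $\mathcal D_0$ has this form.

The particle reflects specularly, and between collisions
$$\dot q=(\cos\theta,\sin\theta),\qquad \dot\theta=h(E,q,\theta).$$
The parameter $E$ ranges over the closed unit ball $P\subset\mathbb R^d$, and $h$ is small in $C^5(P\times\mathbb T^2\times S^1)$. The thermostat with field $\mathbf E=\varepsilon E$ is the case $h=\varepsilon E\cdot(-\sin\theta,\cos\theta)$.

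The collision map $F$ acts on $\mathcal M=\Sigma\times[-\pi/2,\pi/2]$, with the usual coordinates $(s,\varphi)$. Let $\lambda=c_0\cos\varphi\,ds\,d\varphi$ be the smooth reference probability measure. Let $\nu_E$ and $\mu_E$ be the SRB measures of the map and of the flow.

We write $F^ix=x_i=(s_i,\varphi_i)$, and $a_i$ for the flight from $x_i$ to $x_{i+1}$. A *flight observable* is a $\mathbb Z^2$-invariant $C^2$ function $f(E,q,q')$ of the parameter and of the endpoints of a flight, lifted to the plane. We abbreviate $\int f(a_0)\,d\nu_E$ to $\nu_E(f)$.

Every $C^2$ function on $\mathcal M$ gives a flight observable. So does the integral $f_G$ along the flight of any $G\in C^2(\mathbb T^2\times S^1)$, and
$$\mu_E(G)=\nu_E(f_G)/\nu_E(f_1).\tag{1}$$
In particular, (1) applies to the current $J=\mu_E(\dot q)$.

A Borel subset of $C^r(\Sigma)$ is *shy* if some compactly supported probability measure vanishes on all its translates [HSY]. This is the standard infinite-dimensional substitute for Lebesgue measure zero. Shy sets have empty interior.

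### New results

There are $\kappa,\alpha>0$, depending only on $\mathcal D_0,N,r,d$, for which the following theorems hold. Let $\|h\|_{C^5}\le\kappa$ and $\mathcal U=\{u:\|u\|_{C^r}<\kappa\}$.

**Theorem A (every table).** For every $u\in\mathcal U$ and every flight observable $f$,
$$|\nu_E(f)-\nu_{E'}(f)|\le C_f\,|E-E'|\,\big(1+\big|\log|E-E'|\big|\big).$$

**Theorem B (almost every table).** There is a Borel set $\mathcal G\subset\mathcal U$, with $\mathcal U\setminus\mathcal G$ shy, with the following property. For every $u\in\mathcal G$ and every flight observable $f$, the function $E\mapsto\nu_E(f)$ is $C^{1+\alpha}$ on all of $P$. Moreover,
$$\nabla_E\,\nu_E(f)=\lim_{n\to\infty}\nabla_E\int f(a_{n-1})\,d\lambda ,$$
and the convergence is exponentially fast, uniformly on $P$.

The derivative on the right is given explicitly by (9) below. By (1), the same regularity holds for $\mu_E(G)$.

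**Corollary.** For the thermostatted Lorentz gas there is $\varepsilon>0$ such that, on $\{|\mathbf E|\le\varepsilon\}$, the current is log-Lipschitz for every $u\in\mathcal U$ and is $C^{1+\alpha}$ for all $u\in\mathcal U$ outside a shy set.

No field values are excluded. Theorem B does not decide the question for a prescribed table, such as the circular one in [BDL]. It does show that any failure of $C^1$ regularity at small fields is removed by an arbitrarily small $C^r$ deformation.

### Method

Section 3 gives an exact formula for the derivative at finite time. Its difficult terms are integrals over the grazing set $\partial\mathcal M$ of a function of the past times a function of the future. Such two-sided integrals appear in [CD], and their decay is the billiard analogue of the conditional mixing in [W].

We prove this decay in Section 6, by adding independent small bumps to the boundary at all scales. On average, a bump at one collision decouples the future from the past. Each bump affects only a small fraction of the orbits, so the integral is concentrated around its average. The concentration is strong enough to handle all fields and all observables at once.

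## 2. Preliminaries

Throughout, $\|u\|_{C^r}\le3\kappa$ and $\|h\|_{C^5}\le\kappa$. The positive constants $c,C$ may change from line to line. They are uniform in $u,h,E$ and in all sufficiently small $\kappa$. Prefactors may also depend on $f$, and those written $C_u$ on $u$ and $h$. Exponents never do. We decrease $\kappa$ finitely many times.

The norm $\|\cdot\|$ is the supremum plus the Lipschitz constant. Time reversal replaces $h$ by $-h(E,q,\theta+\pi)$, so every estimate for the future has a counterpart for the past.

### 2.1 Geometry of flights

We work in the plane and count tangencies as collisions. A point $x\in\mathcal M$, possibly in $\partial\mathcal M$, is *regular* if $\cos\varphi_i>0$ for all $i\ne0$.

**Convexity and horizon.** Trajectories have curvature at most $\kappa$. So along a trajectory outside a scatterer and within distance $4L$ of it, every critical point of the distance to that scatterer is a nondegenerate minimum. In particular, a flight joins distinct scatterers.

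By compactness, every segment of length $L$ penetrates some scatterer to depth $c$. Hence unobstructed trajectories have length at most $L$. Also,
$$\operatorname{dist}(s_i,s_{i+1})\ge c,\qquad\text{and}\qquad \operatorname{dist}(s_{-1},s_1)\ge c\ \text{ if }x_0\in\partial\mathcal M.\tag{2}$$
Otherwise an unobstructed trajectory would be close to a segment from a point to one of its nonzero lattice translates. The periodic line containing that segment would then never penetrate to depth $c$.

**Derivatives.** By the implicit function theorem, points $q,q'$ with $c\le|q-q'|\le3L$ are joined by a unique nearly straight solution of the equations of motion. It depends $C^5$ on $(E,q,q')$.

An *arc* $a=(E,q,q')$ is such a curve that leaves one scatterer at $q=\gamma_u(s)$ and arrives at another at $q'=\gamma_u(s')$. Tangential departure and arrival are allowed, and other scatterers are ignored. The distance between arcs is the distance between their triples modulo $\mathbb Z^2$, truncated at $1$.

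The collision angles $\varphi^-(a)$ at departure and $\varphi^+(a)$ at arrival are $C^4$ functions on a neighbourhood of the set of arcs. The usual billiard formulas [CM, (2.26)] give
$$Q(a):=\frac{\partial(-\varphi^-,\varphi^+)}{\partial(s,s')}=\begin{pmatrix}\mathcal K+\tau^{-1}\cos\varphi^-&\tau^{-1}\cos\varphi^+\\ \tau^{-1}\cos\varphi^-&\mathcal K'+\tau^{-1}\cos\varphi^+\end{pmatrix}+O(\kappa),\tag{3}$$
where $\tau=|q-q'|$ and $\mathcal K,\mathcal K'$ are the boundary curvatures.

Moving $q'$ along the arc does not change the initial direction. Hence $Q_{12}=b(a)\cos\varphi^+$ exactly, where $b=\tau^{-1}+O(\kappa)$ is $C^3$. Likewise $Q_{21}$ is a positive multiple of $\cos\varphi^-$. In each column of $Q$, the diagonal entry exceeds the other entry by at least $c$.

Call a tangent vector *nondecreasing* if $ds\,d\varphi\ge0$. By (3), the image under $DF$ of such a vector satisfies
$$|ds_1|\asymp\frac{|ds|+|d\varphi|}{\cos\varphi_1},\qquad c\le\frac{d\varphi_1}{ds_1}\le C.\tag{4}$$

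**Densities.** The flow has divergence $\partial_\theta h$. By Liouville's formula, $F^k_*\lambda=\rho_k\lambda$, where
$$\rho_k=\prod_{i=-k}^{-1}\rho(a_i)\le e^{C\kappa k},\qquad \rho(a)=\frac{|\gamma_u'(s')|}{|\gamma_u'(s)|}\exp\Big(-\int_a\partial_\theta h\Big).$$

**Near tangencies.** For a scatterer $S$ other than the two at the ends of a flight $a$, let $y_S(a)$ be the distance from $a$ to $S$. The *clearance* of $a$ is $y(a)=\min_Sy_S(a)$.

Where $y_S$ is small, it extends as a signed $C^2$ function of the arc. In terms of the initial point,
$$\pm dy_S=(\tau'\mathcal K+\cos\varphi+O(\kappa))\,ds+(\tau'+O(\kappa))\,d\varphi,$$
where $\tau'\ge c$ is the time of closest approach. So along a nondecreasing curve, the derivative of $y_S$ is bounded away from zero wherever $y_S$ is small.

It follows that a nondecreasing curve of bounded length is cut by the discontinuities of $F$ into at most $C$ pieces. It also follows that such a curve meets $\{y(a_0)<\epsilon\}$ in length at most $C\epsilon$.

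Flights passing close to $S$ in a given sense are parametrized by $y=y_S$ and by the coordinate $s$ of the nearest point of $S$. The flux of $dq\,d\theta$ through the section of closest approaches is $\ddot y\,dq$, where $\ddot y$ is the second time derivative of the distance to $S$. Liouville's formula therefore shows that, on these flights,
$$\lambda=\mathcal J(s,y)\,ds\,dy,\qquad \mathcal J\le C,\qquad \lim_{y\to0}\mathcal J(s,y)=c_0\,\mathcal K^*\rho(a_{-1}).\tag{5}$$
Here $\mathcal K^*=\mathcal K\pm h$ is the value of $\ddot y$ at tangency. The limit holds whenever the grazing point $(s,\pm\pi/2)$ is regular, and $a_{-1}$ is the flight arriving at that point.

**Locality.** Suppose we change $u$ only on a closed interval $I\subset\Sigma$, by an amount much smaller than $\delta$. An orbit segment with no collision in $I$ and all clearances at least $\delta$ remains an orbit segment. Its coordinates $x_i$ and weights $\rho(a_i)$ are unchanged. Indeed, by convexity each flight still meets its two end scatterers only at its endpoints, and the clearance keeps it away from all the others.

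### 2.2 The imported statistical results

A *standard family* $\mathsf G$ is a superposition of measures on homogeneous unstable curves $W$ of bounded length and curvature. The densities $\varrho_W$ must have uniformly dynamically Hölder logarithms; a uniform $1/3$-Hölder bound suffices. Let $\mathcal Z(\mathsf G)$ be the sum, or integral, of $\sup\varrho_W$ over the family. This is comparable to the usual $\mathcal Z$-function [CM, §7.4].

We use the following results of Chernov [C1, C2], in particular the growth lemma and [C2, Proposition 2.2]. They hold on a fixed table, uniformly over forces that are small in $C^1$ and bounded in $C^2$.

* $DF^n$ expands unstable vectors by at least $ce^{cn}$.
* The images $F_*^n\mathsf G$ are standard families with uniform regularity, and $\mathcal Z(F^n_*\mathsf G)\le C\big(e^{-cn}\mathcal Z(\mathsf G)+\mathsf G(1)\big)$.
* If $\mathcal Z(\mathsf G)\le C\,\mathsf G(1)$, then $|\mathsf G(g\circ F^n)-\mathsf G(1)\nu_E(g)|\le Ce^{-cn}\,\mathsf G(1)\|g\|$.

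The constants are also uniform in $u$. To see this, identify $\mathbb R^2$ with $\mathbb C$ and put $\zeta=\gamma_u'/\gamma_0'$. With a cutoff $\chi_0$ equal to $1$ near $0$, define
$$\Psi(\gamma_0+vN)=\gamma_0+vN+\chi_0(v)\,\big(u+v(\zeta-1)\big)N,$$
and extend $\Psi$ by the identity. This diffeomorphism maps $\mathcal D_0$ to $\mathcal D_u$ and is $O(\kappa)$-close to the identity in $C^4$. On the boundary its derivative is multiplication by $\zeta$, which preserves angles. Pulling back trajectories therefore gives a specular billiard on $\mathcal D_0$, with a force of $C^2$ norm $O(\kappa)$ and the same collision map.

### 2.3 Consequences

A *horizontal circle* means a set $\Sigma\times\{\varphi\}$, where $\varphi=\pm\pi/2$ is allowed.

**Lemma 1.** Let $\Gamma$ be a horizontal circle or a vertical segment, with its length measure $|\cdot|$.

(a) For $n\ge1$, the distribution of $s_n$ has density at most $C$, and that of $\varphi_n$ has density at most $C\cos\varphi$. For $n\ge0$, we have $|\{y(a_n)<\epsilon\}|\le C\epsilon$. Almost every point of $\Gamma$ is regular.

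(b) $\big|\int_\Gamma(g\circ F^n-\nu_E(g))\big|\le Ce^{-cn}\|g\|$.

(c) $\big|\int\psi\,(g\circ F^n-\nu_E(g))\,\rho_k\,d\lambda\big|\le Ce^{-cn}\|\psi\|\|g\|$ for all $k\ge0$.

(d) For a flight observable $f$ and $0<\epsilon<1$, there is $g$ with $\|g\|\le C\epsilon^{-2}$ such that, for all $n\ge0$,
$$\int_\Gamma|f(a_n)-g(x_n)|\le C\epsilon,\qquad|\nu_E(f)-\nu_E(g)|\le C\epsilon.$$
Consequently, $\big|\int f(a_n)\,d\lambda-\nu_E(f)\big|\le Ce^{-cn}$.

*Proof.* By (3) and (4), $F\Gamma$ consists of at most $C$ unstable curves of bounded curvature. The image density is $\cos\varphi$ times a function with bounded Lipschitz logarithm. Cutting along the homogeneity lines $|\varphi|=\pi/2-j^{-2}$ gives a standard family with $\mathcal Z\le C\sum j^{-2}\le C$. All later images also have $\mathcal Z\le C$.

So if a set meets every curve of one of these families in length at most $\epsilon$, its measure is at most $C\epsilon$. This gives the bounds for $s_n$ and $y(a_n)$. For $\varphi_n$, apply it at time $n-1$, or directly on $\Gamma$ if $n=1$. By (4), on each continuity piece $\varphi_n$ is monotone with derivative at least $c/\cos\varphi_n$ in modulus. Regularity follows from these bounds and their time reversals. This proves (a).

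Part (b) is trivial if $|\Gamma|\le e^{-cn/2}$. Otherwise $\mathcal Z\le C|\Gamma|$ after $n/2$ steps, and equidistribution applies.

For (c), foliating $\mathcal M$ by long unstable curves shows that $\lambda$ is a standard family with $\mathcal Z\le C$. The same then holds for $\rho_k\lambda$ and for $(2+\psi/\|\psi\|)\rho_k\lambda$. Apply equidistribution to both.

For (d), fix a smooth nondecreasing function $\chi$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Put
$$g=f(a_0)\,\chi(\cos\varphi_1/\epsilon)\prod_S\chi(y_S(a_0)/\epsilon).$$
Then $\|g\|\le C\epsilon^{-2}$. Also $g=f(a_0)$ outside the open set where $\cos\varphi_1<2\epsilon$ or $y(a_0)<2\epsilon$. By (a), this set has measure $O(\epsilon)$ for every image of $\Gamma$ and of $\lambda$. The same bound passes to the weak limit $\nu_E$. The last claim follows from (c) by taking $\epsilon$ exponentially small in $n$. ∎

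**Lemma 2 (stability).** There is a constant $B$ with the following property. Given $u,E,\varphi$ and $n\ge1$, for all $s$ outside a set of measure $Ce^{-n}$, changing $(E,s,\varphi)$ by at most $e^{-Bn}$ and $u$ by at most $e^{-Bn}$ in $C^1$ moves each flight $a_i$, $-n\le i<n$, by at most $e^{-n}$.

*Proof.* The $n$th image of the horizontal circle has at most $C^n$ pieces. Each is an increasing curve of bounded length. By (4),
$$\int\prod_{i=1}^n\frac1{\cos\varphi_i}\,ds\le C^n.$$
By Markov's inequality and Lemma 1(a), outside a set of measure $Ce^{-n}$ the product is at most $e^{Cn}$ and all $n$ clearances are at least $e^{-2n}$.

Suppose a flight has clearance and arrival cosine at least $\epsilon$. Perturb its initial data and the table by $\epsilon'\le c\epsilon^2$. Since $Q_{12}=b\cos\varphi^+$, the equation $\varphi^-(E,s,s')=\varphi$ has a new solution $s'$ within $C\epsilon'/\cos\varphi^+$ of the old one. The corresponding arc is unobstructed, so it is the new flight.

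By induction, errors are amplified by at most $e^{Cn}$ over $n$ steps. Take $B$ large, and argue in the same way for the past. ∎

Lemmas 1(c) and 2 give
$$|\nu_{u,E}(g)-\nu_{u',E'}(g)|\le C\big(\|u-u'\|_{C^1}+|E-E'|\big)^c\,\|g\|.\tag{6}$$

## 3. The derivative at finite time

Let $t$ be one coordinate of $E$, with the others fixed, and let $n\ge1$. The points $s_0,\dots,s_n$ of an orbit solve the $n+1$ equations
$$-\varphi^-(a_0)=-\varphi_0,\qquad \varphi^+(a_{i-1})-\varphi^-(a_i)=0\quad(0<i<n),\qquad \varphi^+(a_{n-1})=\varphi_n .$$
The Jacobian matrix $M$ of the left sides is tridiagonal. It is the sum of the blocks $Q(a_i)$, placed in rows and columns $i,i+1$. By (3), it is uniformly diagonally dominant by columns, even at grazing. A Neumann series gives
$$|(M^{-1})_{ij}|\le C\vartheta^{|i-j|}\qquad\text{for some }\vartheta<1.\tag{7}$$

Consider the open set of $(t,x_0)$ for which none of $x_0,\dots,x_n$ is grazing. On it, $(t,\varphi_0,\varphi_n)$ are local coordinates. Cramer's rule gives $|\partial s_0/\partial\varphi_n|=\prod_i M_{i,i+1}/\det M$. Hence $\lambda=\Omega\,d\varphi_0\,d\varphi_n$, with
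$$\Omega=\frac{c_0}{\det M}\prod_{i=0}^n\cos\varphi_i\prod_{i=0}^{n-1}b(a_i).\tag{8}$$

Let $Z$ be either of the coordinate fields $\partial_t$ and $\partial_{\varphi_n}$. Then $(Zs_i)_i=M^{-1}v$. In the first case $v_i=\partial_t\varphi^-(a_i)-\partial_t\varphi^+(a_{i-1})$, with absent terms omitted. In the second case $v_i=\delta_{in}$. In both cases $Zs_i$ is bounded uniformly in $i$ and $n$.

These formulas define $Zs_i$ for any finite string of arcs $\mathbf a=(a_i)_{-k\le i<m}$. By the chain rule, they also define $Z$ of any $C^1$ function of an arc of the string. Pad strings on both sides with a symbol $\emptyset$, at distance $1$ from every arc. A bounded function $w$ on a set of strings is *quasi-local* if
$$|w(\mathbf a)-w(\mathbf a')|\le C\sum_i\vartheta^{|i|}\operatorname{dist}(a_i,a_i').$$
Write $w_{k,m}(x)$ for its value on the flights $a_{-k},\dots,a_{m-1}$ of $x$. Sums and products of quasi-local functions are quasi-local.

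For bounded $i,j$, both $(M^{-1})_{ij}$ and $Zs_i$ are quasi-local. To see this, extend $M$ by the identity and $v$ by zero outside the string. Row $l$ of $M$ and the entry $v_l$ are Lipschitz functions of $(a_{l-1},a_l)$. Now use (7) and the identity $M^{-1}-M'^{-1}=M^{-1}(M'-M)M'^{-1}$. It follows that $Z$ of any $C^2$ function of $a_i$ is quasi-local, for bounded $i$.

**Proposition 3.** For each choice of $Z$ there are quasi-local functions $w,\hat w$ with the following property. For a $C^1$ function $f$ of an arc, put
$$\begin{aligned}R_n(f)={}&\int Zf(a_{n-1})\,d\lambda+\sum_{m=0}^n\int_{\mathcal M}w_{n-m,m}\,f(a_{m-1})\,\rho_{n-m}\,ds\,d\varphi\\&+\sum_{m=1}^n\int_{\partial\mathcal M}\hat w_{n+1-m,m}\,f(a_{m-1})\,\rho_{n+1-m}\,ds.\end{aligned}\tag{9}$$
In the boundary term with $m=1$, $f$ is evaluated on the arc $\hat a$ obtained by joining $a_{-1}$ and $a_0$.

If $Z=\partial_t$, then $R_n(f)$ is continuous in $E$ and equals $\partial_t\int f(a_{n-1})\,d\lambda$. If $Z=\partial_{\varphi_n}$, then $R_n(f)=0$.

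*Proof.* Put
$$\chi_\epsilon=\prod_{i=0}^n\chi(\cos\varphi_i/\epsilon)\prod_{i=0}^{n-1}\prod_S\chi(y_S(a_i)/\epsilon).$$
For $t$ in a compact interval, this function is compactly supported in the open set above. The divergence of $Z$ is $Z\log\Omega$. Therefore, with $f=f(a_{n-1})$, the integral
$$\int\big(\chi_\epsilon\,Zf+\chi_\epsilon f\,Z\log\Omega+f\,Z\chi_\epsilon\big)\,d\lambda\tag{10}$$
equals $\partial_t\int\chi_\epsilon f\,d\lambda$ in the first case and $0$ in the second. We let $\epsilon\to0$ with $n$ fixed.

*The divergence term.* Define
$$w=c_0\Big[-\sin\varphi_0\,Z\varphi_0+\cos\varphi_0\,\big(Z\log b(a_0)-(M^{-1}ZM)_{00}\big)\Big].\tag{11}$$
Here $\varphi_0=\varphi^-(a_0)$. If $a_0=\emptyset$, use $\varphi_0=\varphi^+(a_{-1})$ and omit the term with $b$. This function is quasi-local. By (8),
$$Z\log\Omega=\sum_{k=0}^n\frac{w_{k,n-k}(x_k)}{c_0\cos\varphi_k}.$$
In the $k$th term, change variables to $x_k$. The denominator cancels against the density of $\lambda$. Dominated convergence then gives the first line of (9).

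*The cutoff terms.* Differentiating $\chi(\cos\varphi_k/\epsilon)$ contributes at most $C\epsilon^{-1}\lambda\{\cos\varphi_k\le2\epsilon\}=O(\epsilon)$.

When differentiating $\chi(y_S(a_k)/\epsilon)$, use the coordinates $(s,y)$ of (5). The integrand is the approximate identity $\epsilon^{-1}\chi'(y/\epsilon)$ times a bounded function. For almost every $s$, the grazing point $(s,\pm\pi/2)$ is regular. As $y\to0$, the orbit then converges to the orbit of that point with two flights joined, and all other cutoffs eventually equal $1$.

The limiting orbit has $k+1$ flights before the grazing point and $m=n-k$ after it. By (5) and dominated convergence, we obtain the second line of (9) with
$$\hat w=c_0\,\mathcal K^*\,Zy_S(\hat a).$$
Here $S$ is the grazed scatterer, and $Z$ is computed for the string in which $a_{-1},a_0$ are replaced by $\hat a$. Joining is a Lipschitz operation, so $\hat w$ is quasi-local.

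The integrals (10) are bounded uniformly in $\epsilon$ and $t$. We may therefore pass to the limit in the identity integrated over $t$. Finally, regular orbits depend continuously on $E$, so $R_n(f)$ is continuous by dominated convergence. ∎

## 4. Proof of Theorem A

We first show that the densities $\rho_k$ converge weakly on every horizontal circle, including the grazing ones.

**Lemma 4.** For every $\varphi\in[-\pi/2,\pi/2]$ and every Lipschitz function $\psi$ on $\Sigma$,
$$\Big|\int\psi(s)\,(\rho_{k+1}-\rho_k)(s,\varphi)\,ds\Big|\le Ce^{-ck}\|\psi\|.$$
In particular, $\int\rho_k(s,\varphi)\,ds\le C$.

*Proof.* We may assume that $\psi$ is $C^1$ and $\|\psi\|\le1$. Put $T_k(\varphi)=\int\psi\rho_k\,ds$. By Lemma 2, $T_k$ is continuous on the closed interval.

Let $\zeta\in C^1_c(-\pi/2,\pi/2)$. Apply Proposition 3 with $n=k$, $Z=\partial_{\varphi_k}$ and
$$f=\psi(s')\,\zeta(\varphi^+)/\cos\varphi^+.$$
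In the first term of (9), differentiating $1/\cos\varphi^+$ produces a term that cancels the sine term of (11) for $m=0$. So the first term and the $m=0$ term add up to
$$c_0\int T_k\,\zeta'\,d\varphi+O\big(e^{C\kappa k}\|\zeta\|_{L^1}\big).$$

For $m\ge1$, Lemma 1(a) gives $\int|\zeta(\varphi_m)|/\cos\varphi_m\,ds\le C\|\zeta\|_{L^1}$ on every horizontal circle. So each remaining term is $O(e^{C\kappa k}\|\zeta\|_{L^1})$. Since $R_k(f)=0$, the function $T_k$ is Lipschitz with constant $Cke^{C\kappa k}$.

Given $\varphi$, choose $\zeta$ with $\|\zeta\|\le C\epsilon^{-3}$ such that $\zeta\cos$ is a probability density supported within $2\epsilon$ of $\varphi$. Lemma 1(c), applied to $g=\psi\zeta$, gives
$$\Big|\int(T_{k+1}-T_k)\,\zeta\cos\Big|\le C\epsilon^{-3}e^{-ck}.$$
Hence
$$|T_{k+1}(\varphi)-T_k(\varphi)|\le C(k+1)e^{C\kappa k}\epsilon+C\epsilon^{-3}e^{-ck}.$$
Take $\epsilon=e^{-ck/4}$ and $\kappa$ small. ∎

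Now let $U_n(E)=\int f(a_{n-1})\,d\lambda$. By Lemma 4, every integral in (9) is bounded, so $|\nabla U_n|\le Cn$. By Lemma 1(d),
$$|\nu_E(f)-\nu_{E'}(f)|\le Cn|E-E'|+Ce^{-cn}.$$
Taking $n$ of order $1+\big|\log|E-E'|\big|$ proves Theorem A. ∎

## 5. From conditional mixing to linear response

The following theorem is proved in Section 6.

**Theorem C (conditional mixing on the grazing set).** There are $c_1,C_1>0$, independent of $\kappa$, with the following property. For all $u\in\mathcal U$ outside a shy set, there is $C_u$ such that
$$\Big|\int_{\partial\mathcal M}\psi\,\big(g\circ F^m-\nu_E(g)\big)\,\rho_k\,ds\Big|\le C_u\,e^{C_1\kappa k-c_1m}\,\|\psi\|\|g\|\tag{12}$$
for all $E\in P$, all Lipschitz $\psi,g$, and all $k,m$ with $0\le k\le m^{3/2}$.

Let $\mathcal G$ be the set of $u\in\mathcal U$ satisfying (12) with some constant. By Lemma 2 and (6), the left side of (12) is continuous in $u$. So $\mathcal G$ is a countable union of relatively closed sets, and in particular it is Borel.

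### Proof of Theorem B

Fix $u\in\mathcal G$ and take $Z=\partial_t$. Since $R_n(1)=0$, at any given $E$ we may replace $f$ by $\bar f=f-\nu_E(f)$ in the two sums of (9). Each summand then has the form
$$I_{k,m}=\int w_{k,m}\,\bar f(a_{m-1})\,\rho_k\,d\sigma .$$
Here $w$ is quasi-local, and $\sigma$ is either area on $\mathcal M$ or length on $\partial\mathcal M$.

We use the following approximation. Let $X$ be a bounded function of $a_{-n},\dots,a_{n-1}$ that changes by at most $C\epsilon$ when every flight moves by at most $\epsilon$. Let $\psi$ be its $\sigma$-average over balls of radius $e^{-Bn}$. By Lemma 2,
$$|\psi|\le C,\qquad\|\psi\|\le Ce^{Bn},\qquad\int|X-\psi|\,d\sigma\le Ce^{-n}.\tag{13}$$

**Step 1: long past.** Let $A$ be a large integer, and suppose $k\ge A(m+1)$. Put $n=\lfloor k/A\rfloor$. By quasi-locality, $w_{k,m}$ and $w_{k+1,m}$ are within $C\vartheta^n$ of $w_{n,m}$.

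Apply (13) to $X=w_{n,m}\bar f(a_{m-1})$, and then Lemma 4 on each horizontal circle. This gives
$$|I_{k+1,m}-I_{k,m}|\le Ce^{C\kappa k-cn}+Ce^{Bn-ck}.$$
Fix $A$ so large that the second term decays exponentially in $k$. Then take $\kappa$ small. We obtain
$$|I_{k+1,m}-I_{k,m}|\le Ce^{-ck}\qquad\text{for }k\ge A(m+1).\tag{14}$$

The first term of (9) equals $\int c_0\cos\varphi\,Zf(a_{-1})\,\rho_n\,ds\,d\varphi$. The factor multiplying $\rho_n$ is quasi-local, so the same argument shows that this term converges exponentially fast.

**Step 2: long future.** Suppose $k\le A(m+1)$ and $m$ is large. Put $n=\lfloor\epsilon m\rfloor$, where $\epsilon$ is a small constant.

Truncate $w_{k,m}$ to the indices in $[-n,n)$ and replace it by the function $\psi$ of (13). By Lemma 1(d), replace $\bar f(a_{m-1})$ by $g\circ F^{m-1}-\nu_E(g)$, with $\|g\|\le Ce^{2n}$. The total error is at most $Ce^{C\kappa k-cn}$.

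If $\sigma$ is length on $\partial\mathcal M$, apply (12). If $\sigma$ is area, replace $\psi$ by $\psi\cos\varphi/\max(\cos\varphi,e^{-n})$, at a further cost of $Ce^{C\kappa k-n}$, and apply Lemma 1(c). In both cases,
$$|I_{k,m}|\le C_u\,e^{C\kappa k}\big(e^{-cn}+e^{(B+4)n-cm}\big).$$
Choose $\epsilon$ small and then $\kappa$ small. This gives
$$|I_{k,m}|\le C_ue^{-cm}\qquad\text{for }k\le A(m+1).\tag{15}$$
For bounded $m$, the estimate (15) is trivial.

**Step 3: convergence.** By (14) and (15), the limit $I_m=\lim_kI_{k,m}$ exists, and
$$|I_m|\le C_ue^{-cm},\qquad|I_{k,m}-I_m|\le C_ue^{-c(k+m)}.$$
In (9), $k+m$ equals $n$ or $n+1$. Hence $R_n(f)=\partial_tU_n$ converges to a limit $R$, with error at most $C_ue^{-cn}$ uniformly on $P$. Since $U_n\to\nu_E(f)$, the function $E\mapsto\nu_E(f)$ is $C^1$ and $\partial_t\nu_E(f)=R$.

**Step 4: Hölder continuity.** Suppose $|E-E'|\le e^{-Bn}$. By Lemma 2 and quasi-locality, the values of (9) at $E$ and $E'$ differ by at most $Cn^2e^{C\kappa n-n}$. Therefore $|R(E)-R(E')|\le C_ue^{-cn}$. So $R$ is Hölder with exponent $\alpha=c/B$. ∎

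## 6. Proof of Theorem C

### 6.1 The random table

Fix a smooth function $\beta$ supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. At *level* $\ell$, put $\delta=2^{-\ell}$. Divide each circle of $\Sigma$ into equal intervals $I_j$, of length between $\delta/2$ and $\delta$. Let $o_j$ be the centre of $I_j$, and put $\hat I_j=[o_j-2\delta,o_j+2\delta]$. Define
$$u^{(\ell)}(s)=\delta^{r+1}\sum_j\beta\Big(\frac{s-o_j}{\delta}\Big)\Big(\xi_j+\eta_j\,\frac{s-o_j}{\delta}\Big).$$
All the variables $\xi_j,\eta_j$, at all levels, are independent and uniform on $[-1,1]$.

We have $\|u^{(\ell)}\|_{C^r}\le C2^{-\ell}$. So for large $\ell_0$, the sum $u^\omega=\sum_{\ell\ge\ell_0}u^{(\ell)}$ always has norm at most $\kappa$, and its law has compact support in $C^r$.

We will show that if $\|u_0\|_{C^r}\le2\kappa$, then $u=u_0+u^\omega$ satisfies (12) almost surely. For any other $u_0$, this sum never lies in $\mathcal U$. This will prove Theorem C.

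Below, $x_0=(s,\pm\pi/2)$ with a fixed sign, and $|\cdot|$ denotes measure in $s$.

### 6.2 Decoupling at one collision

Fix $E$ and a large level $\ell$, and freeze all the other levels. Fix integers $0\le k\le\ell^2$ and $1\le p<m\le\ell^2$.

Let $z=(s_{-k},\dots,s_p,\rho_k)$ record the past. Consider
$$H(s)=\Phi(z;x_m),$$
where $\Phi$ is a Borel function with $|\Phi|\le1$ that does not depend on the level-$\ell$ variables. Define the set of orbits that revisit the site of the $p$th collision:
$$\mathrm{Ret}=\{s:\operatorname{dist}(s_i,s_p)\le3\delta\text{ for some }i\in[-k,m]\setminus\{p\}\}.$$

**Lemma 5.** Suppose that
$$\Big|\int_V\Phi(z;F^{m-p}x)\,d\varphi\Big|\le\epsilon\,\delta^r\tag{16}$$
for every value of the level-$\ell$ variables, every fixed $z$, and every vertical segment $V$ of length at most $\delta^r$. Then, with probability at least $1-\exp(-\delta^{-1/2})$,
$$\Big|\int H\,ds\Big|\le C\epsilon+C\delta^{1/5}+3\,|\mathrm{Ret}|.$$

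*Proof.* Put $X_\pm=\pm\int H\,ds-3|\mathrm{Ret}|$.

**Concentration.** Change one pair $(\xi_j,\eta_j)$. By locality, the orbit segment $x_{-k},\dots,x_m$ is unaffected unless it has a collision in $\hat I_j$ or a clearance below $\delta$. By Lemma 1(a), such $s$ have measure at most $C\ell^2\delta$, in every table. So $X_\pm$ changes by at most $C\ell^2\delta$. There are at most $C/\delta$ pairs.

McDiarmid's inequality [M] states the following. If changing the $j$th of finitely many independent variables changes $X$ by at most $d_j$, then
$$\mathbb P(X-\mathbb EX\ge v)\le\exp\Big(-2v^2\Big/\sum_j d_j^2\Big).$$
Here $\sum d_j^2\le C\ell^4\delta$. Thus, for large $\ell$,
$$\mathbb P\big(X_\pm\ge\mathbb EX_\pm+\delta^{1/5}\big)\le\tfrac12\exp(-\delta^{-1/2}).$$
It remains to prove that $\mathbb EX_\pm\le C\epsilon+C\ell^2\delta$.

**Averaging over one bump.** Fix $j$ and all the variables except $(\xi,\eta)=(\xi_j,\eta_j)$. Write $\mathcal D(\xi,\eta)$ for the table. Let $Y_j$ be the set of $s$ whose orbit in $\mathcal D(0,0)$ satisfies
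$$s_p\in I_j,\qquad\cos\varphi_p\ge\delta,\qquad s_i\notin\hat I_j\ \text{ and }\ y(a_i)\ge\delta\quad(-k\le i<p).$$
This set does not depend on $(\xi,\eta)$.

Fix $s\in Y_j$. By locality, the points $x_{-k},\dots,x_{p-1}$ are the same in all the tables $\mathcal D(\xi,\eta)$. So is the trajectory leaving $x_{p-1}$. Parametrize this trajectory by time $t$, with $t=0$ at its collision in $\mathcal D(0,0)$.

Near $t=0$, write the trajectory as $\gamma(\bar s(t))+v(t)N(\bar s(t))$, where $\gamma$ is the boundary of $\mathcal D(0,0)$. Then $v(0)=0$, $|v'(0)|\ge c\delta$ and $|v''|\le C$. The collision in $\mathcal D(\xi,\eta)$ occurs at a time
$$|t|\le C\delta^{r+1}/|v'(0)|\le C\delta^r.$$
In this range the bump $\beta$ equals $1$, so the collision time is determined by
$$\xi=\delta^{-r-1}v(t)-\eta\,\frac{\bar s(t)-o_j}{\delta}.$$
Differentiating gives $\partial_t\xi=\delta^{-r-1}v'(0)(1+O(\delta))$. So $(t,\eta)$ are coordinates on the square $[-1,1]^2$, and
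$$d\xi\,d\eta=\delta^{-r-1}|v'(0)|\,(1+O(\delta))\,dt\,d\eta.\tag{17}$$

Each fibre $\{t=\text{const}\}$ is a straight segment in the square. Along it, the $p$th collision point and the whole record $z$ are constant. The boundary tangent at the collision point is $T=T_0+\eta\delta^rN$, where $T_0$ is constant along the fibre. The outgoing direction is $\theta_{\rm out}=2\arg T-\theta_{\rm in}$. Hence
$$\frac{d\theta_{\rm out}}{d\eta}=2\delta^r\,\frac{T\wedge N}{|T|^2}=b_t\,\delta^r(1+O(\delta)),\qquad c\le|b_t|\le C,\tag{18}$$
with $b_t$ constant along the fibre.

Take the table at the midpoint of the fibre as a *reference table*. Define $H_j(s)$ in the same way as $H(s)$, except that after the $p$th collision the outgoing trajectory is followed in the reference table.

As $\eta$ runs along the fibre, the outgoing vectors form a vertical segment in the collision space of the reference table. Its length is at most $C\delta^r$. By (16) and (18), $\big|\int H_j\,d\eta\big|\le C(\epsilon+\delta)$ on each fibre. By (17) and the bound on $|t|$,
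$$\big|\mathbb E_{\xi_j,\eta_j}H_j(s)\big|\le C(\epsilon+\delta)\qquad\text{for }s\in Y_j.\tag{19}$$

**Summing over the bumps.** Call $s$ *clean* if its orbit in the actual table satisfies all of the following:

* $s\notin\mathrm{Ret}$;
* $\cos\varphi_p\ge2\delta$, and $y(a_i)\ge2\delta$ for $-k\le i<m$;
* $s_p$ is at distance at least $\delta^2$ from the endpoints of all the intervals $I_j$.

By Lemma 1(a), the points that are not clean have measure at most $|\mathrm{Ret}|+C\ell^2\delta$.

If $s\in Y_j$, then the actual point $s_p$ lies within $C\delta^r$ of $I_j$. So every $s$ belongs to at most two of the sets $Y_j$.

Now let $s$ be clean, with $s_p\in I_j$. No other collision of its orbit segment lies in $\hat I_j$. Removing the $j$th bump therefore preserves the earlier collisions and moves $x_p$ by $O(\delta^r)$. Thus $s\in Y_j$, and $s$ belongs to no other $Y_{j'}$. Its later flights are also flights of the reference table, so $H_j(s)=H(s)$.

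It follows that
$$\Big|\int H\,ds-\sum_j\int_{Y_j}H_j\,ds\Big|\le3\,|\mathrm{Ret}|+C\ell^2\delta.$$
Take expectations, and use (19) together with $\sum_j|Y_j|\le2|\Sigma|$. This gives $\mathbb EX_\pm\le C\epsilon+C\ell^2\delta$. ∎

### 6.3 Estimates for all fields at once

Define
$$D_{i,j}(\epsilon)=\sup_{E\in P,\ \pm}\big|\{s:\operatorname{dist}(s_i,s_j)\le\epsilon\}\big|.$$

**Lemma 6.** Almost surely, the following hold for all large $\ell$ and all $0\le k\le\ell^2$, $2\le m\le\ell^2$.

(a) If $1\le p<m$ and $-k\le i\le p$, then
$$D_{i,m}(\delta^{r+1})\le C\delta^{1/5}+3\sum_{j\in[-k,m]\setminus\{p\}}D_{p,j}(3\delta).$$

(b) For all $E\in P$ and all $\psi,g$ with $\|\psi\|,\|g\|\le1$, the left side of (12) is at most
$$Ce^{C\kappa k}\Big(\delta^{-r}e^{-cm}+\delta^c+\sum_{j\in[-k,m]\setminus\{1\}}D_{1,j}(3\delta)\Big).$$

The time-reversed statements also hold.

*Proof.* First let $E$ range over an $e^{-B\ell^2}$-net of $P$.

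For (a), let $\Phi$ be the indicator of $\{\operatorname{dist}(s_i,s_m)\le2\delta^{r+1}\}$. By Lemma 1(a), hypothesis (16) holds with $\epsilon=C\delta$.

For (b), take $p=1$. Let $\nu_E^*$ be the SRB measure of the table with level $\ell$ removed, and put
$$\Phi=\tfrac12e^{-C\kappa k}\,\psi(s_0)\,\rho_k\,\big(g(x_m)-\nu_E^*(g)\big).$$
By (6), $|\nu_E(g)-\nu_E^*(g)|\le C\delta^c$ for all values of the level-$\ell$ variables. By Lemma 1(b), hypothesis (16) holds with $\epsilon=C(\delta^{-r}e^{-cm}+\delta^c)$.

Let $\psi$ and $g$ range over $\delta^{1/5}$-nets, in the supremum norm, of the unit Lipschitz balls. Discretizing arguments and values shows that these nets need at most $\exp(C\ell\delta^{-2/5})$ elements.

In total, we apply Lemma 5 at most $\exp(C\ell^2+C\ell\delta^{-2/5})$ times at level $\ell$. Each application fails with probability at most $\exp(-\delta^{-1/2})$, whatever the other levels are. By the Borel–Cantelli lemma, almost surely none fails for large $\ell$.

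To pass from the net to all $E$, use (6) and Lemma 2 with $n=\ell^2$. To pass to all $\psi$ and $g$, use uniform approximation. The resulting errors are absorbed in the stated bounds. The same proof applies to the time-reversed force. ∎

### 6.4 Revisits are rare

Fix a table for which the conclusions of Lemma 6 hold. The rest of the argument is deterministic.

**Late future revisits.** By uniform expansion, there is a constant $j_0$ such that $|ds_1/ds_j|\le1/2$ along the grazing circle for all $j>j_0$. Consider a curve of the $j$th image family on which $s_j$ and $s_1$ belong to the same circle of $\Sigma$. On it, the derivative of $s_j-s_1$ with respect to $s_j$ lies in $[1/2,3/2]$. So the curve meets $\{\operatorname{dist}(s_1,s_j)\le\epsilon\}$ in length at most $C\epsilon$. Since $\mathcal Z\le C$,
$$D_{1,j}(\epsilon)\le C\epsilon\qquad(j>j_0).$$

**Early future revisits.** We show by induction on $p\le j_0$ that
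$$D_{i,j}(\epsilon)\le C_u\,\epsilon^{\alpha_p}\quad(0\le i<j\le p),\qquad\text{where }\alpha_p=\tfrac15(r+1)^{1-p}.$$
The case $p=1$ follows from (2).

For the inductive step, apply Lemma 6(a) with $k=0$ and $m=p+1$. On the right side, the term $j=p+1$ vanishes by (2). The other terms are covered by the inductive hypothesis. Thus $D_{i,p+1}(\delta^{r+1})\le C_u\delta^{\alpha_p}$ for all small dyadic $\delta$. Monotonicity in $\epsilon$ completes the step.

Combining these two estimates with (2), we get
$$D_{1,j}(\epsilon)\le C_u\,\epsilon^c\qquad\text{for all }j\ge-1,\ j\ne1.\tag{20}$$

**Past revisits.** Apply Lemma 6(a) with $p=k=1$ and $i=-1$. By (20),
$$D_{-1,m}(\delta^{r+1})\le C_u\,\ell^2\delta^c\qquad(2\le m\le\ell^2).$$
The same argument for the time-reversed system gives this bound for $D_{1,-m}$.

Use that bound at level $\ell'=\lfloor(\ell-2)/(r+1)\rfloor$, for which $2^{-\ell'(r+1)}\ge3\cdot2^{-\ell}$. Together with (20), it yields
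$$D_{1,j}(3\delta)\le C_u\,\delta^c\qquad\text{for }|j|\le c\ell^2,\ j\ne1.\tag{21}$$

**Conclusion.** Given a large $m$, take $\ell=\lfloor c'm\rfloor$. Choose the constant $c'$ so small that the term $\delta^{-r}e^{-cm}$ in Lemma 6(b) is at most $e^{-cm/2}$.

If $k\le m^{3/2}$, then both $k$ and $m$ lie in the range of (21). Lemma 6(b) bounds the left side of (12) by
$$C_u\,e^{C\kappa k}\big(e^{-cm/2}+\ell^2\,2^{-c\ell}\big)\,\|\psi\|\|g\|.$$
This is (12), with exponents independent of $\kappa$. The finitely many remaining pairs $(k,m)$ are absorbed into $C_u$. Theorem C follows, and the proof of Theorem B is complete. ∎
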